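\documentclass[a4paper, oneside]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[top=2cm, bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
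\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title{Bounded orbits of surface and free group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a semisimple surface group representation into $\GL_d\C$ with bounded mapping class group orbit, we show that unitarity and finiteness of the image can be tested on embedded pairs of pants. Applying this to punctured spheres, we classify the bounded orbits of $\Out(F_n)$ for all $n\geq 3$ and all $d$: the closure of the image is a compact group $H$, and the orbit closure comes from a union of connected components of $H^n$. This proves Gelander's compact analogue of the Wiegold conjecture, and the conjecture of Grunewald--Lubotzky on linear representations of $\Aut(F_n)$.
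\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
The outer automorphisms of a finitely generated group $\pi$ act on the conjugacy classes of representations $\rho\colon\pi\to\GL_d\C$. We say that the orbit of $\rho$ under a subgroup of $\Out(\pi)$ is \emph{bounded} if every trace function is bounded on it, that is, if it is relatively compact in the GIT character variety. Representations that are conjugate into $\UU(d)$, which we call \emph{unitary}, have bounded orbits, and representations with finite image have finite orbits. This article asks which other bounded orbits exist and what their closures are.

Suppose first that $\pi=\pi_1\Sigma$, where $\Sigma$ is a connected oriented surface of finite type and negative Euler characteristic, and consider the pure mapping class group $\Mod(\Sigma)$. In dimension two, simple closed curves give very precise information. Maret proved that an irreducible representation into $\PSL_2\C$ which is \emph{totally elliptic}, meaning that all simple closed curves have elliptic images, is either unitary or one of the genus-$0$ representations of Deroin--Tholozan~\cite{maret, DT}. The latter are called \emph{DT representations} and have bounded orbits. Maret's proof for spheres goes through chains of hyperbolic triangles, one for each pair of pants in a decomposition of $\Sigma$. The representation is unitary exactly when all the triangles are reduced to points.

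When $d$ is large, simple closed curves say much less. The quantum representations studied by Koberda--Santharoubane exist in every genus $g\geq 2$, are fixed by $\Mod(\Sigma)$, and have infinite image, although they send each simple closed curve to an element of finite order~\cite{KS, BKMS}. Our first result says that pairs of pants remain a sufficient test in every dimension.

\begin{defn}
A \emph{pants subgroup} of $\pi_1\Sigma$ is a conjugate of the fundamental group of a pair of pants in some pants decomposition of $\Sigma$. An element of $\GL_d\C$ is \emph{weakly elliptic} if its eigenvalues have modulus $1$, and a subgroup is weakly elliptic if all its elements are.
\end{defn}

By a classical argument of Burnside, a representation has weakly elliptic image if and only if its semisimplification is unitary (see~\cite{bass}).

\begin{thmx}\label{thm:surface}
Let $\rho\colon\pi_1\Sigma\to\GL_d\C$ be a semisimple representation with bounded $\Mod(\Sigma)$-orbit.
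\begin{enumerate}
\item If every pants subgroup has weakly elliptic image, then $\rho$ is unitary.
\item If every pants subgroup has finite image, then $\rho$ has finite image.
\end{enumerate}
\end{thmx}

No relation between $\Sigma$ and $d$ is assumed. Pairs of pants cannot be replaced by simple closed curves, as DT representations show for (1) and quantum representations show for (2).

The fundamental group of a sphere with $n+1$ punctures is the free group $F_n$, and its mapping class group is a subgroup of $\Out(F_n)$. For this larger group, Theorem~\ref{thm:surface} leads to a complete classification.

\begin{thmx}\label{thm:free}
Let $n\geq 3$ and let $\rho\colon F_n\to\GL_d\C$ be a semisimple representation with bounded $\Out(F_n)$-orbit. Then the closure $H$ of $\rho(F_n)$ is compact, and the closure of the $\Aut(F_n)$-orbit of $\rho$ is a union of connected components of $\Hom(F_n,H)=H^n$.
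\end{thmx}

In particular, Theorem~\ref{thm:free} describes every orbit closure of $\Aut(F_n)$ on $K^n$, for every compact Lie group $K$. The bound $n\geq 3$ is optimal, since $\Aut(F_2)$ preserves the conjugacy class of the commutator up to inversion.

Theorem~\ref{thm:surface} is proved in Section~\ref{sec:surface}. Both parts rely on a bounded plurisubharmonic function on the moduli space of $\Sigma$ which tends to zero when a pants decomposition is pinched, and must therefore vanish. For (1), this function is the largest energy in the orbit of $\rho$. For (2), it is the volume of a set of unitary representations with finite pants subgroups. Its vanishing shows that the orbit of $\rho$ is finite, and a theorem of Lasell--Ramachandran on projective surfaces then shows that the image is finite. Theorem~\ref{thm:free} is proved in Section~\ref{sec:free}, by comparing the closures of the images of rank-$2$ free factors at a generic point of the orbit closure.

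\subsection{Applications}
Goldman conjectured that $\Aut(F_n)$ acts ergodically on $K^n$ for $K$ compact connected and $n\geq 3$~\cite{goldman}, and Gelander proved it~\cite{gelander}. Gelander further conjectured that every representation with dense image in a compact simple group has a dense orbit, or equivalently that it is \emph{redundant}: some proper free factor already has dense image (see~\cite{gelander-survey, lubotzky}). This is the compact analogue of Wiegold's conjecture on generating tuples of finite simple groups. It is known when $n$ is large in terms of $K$, by work of Cantat--Dupont--Martin-Baillon~\cite{CDM}, who also describe orbit closures and invariant measures in that range, and of Cohen--Vigdorovich~\cite{CV}. We obtain it for all $n\geq 3$.

\begin{corx}\label{cor:gelander}
Let $K$ be a compact connected Lie group and $n\geq 3$. Every representation $\rho\colon F_n\to K$ with dense image has a dense $\Aut(F_n)$-orbit in $K^n$. If $K$ is semisimple, then some free factor of rank $2$ has dense image under $\rho$.
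\end{corx}

Formanek--Procesi showed that $\Aut(F_n)$ is not linear for $n\geq 3$, by proving that a proper free factor of $\Inn(F_n)\cong F_n$ has virtually solvable image in any linear representation~\cite{FP}. Grunewald--Lubotzky conjectured that the same holds for $\Inn(F_n)$ itself (see~\cite{GL, lubotzky}). This is a question about finite orbits. Landesman--Litt proved that a representation of $F_n$ with finite $\Out(F_n)$-orbit has finite image when $d<\sqrt{\lfloor n/2\rfloor+1}$~\cite{LL}. For semisimple representations, we remove the bound on $d$, and the conjecture follows.

\begin{corx}\label{cor:finite}
Let $n\geq 3$. A semisimple representation $F_n\to\GL_d\C$ has finite $\Out(F_n)$-orbit if and only if it has finite image. Consequently, if $\Gamma\subset\Aut(F_n)$ has finite index, then every representation $\Gamma\to\GL_d\C$ maps $\Gamma\cap\Inn(F_n)$ to a virtually unipotent group.
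\end{corx}

\subsection{Motivations and related work}
In dimension two, bounded mapping class group orbits have been studied in detail by Cantat--Loray~\cite{CL}, Biswas--Gupta--Mj--Whang~\cite{BGMW}, and Bouilly--Faraco--Maret~\cite{BFM}, among others. Maret proposes totally elliptic representations as a generalization of finite orbits and discusses what is known in higher rank~\cite[Sections~1.3--1.4]{maret}. This was our starting point.

Several of the ideas below have precedents. Theorem~\ref{thm:surface}(2) is a non-abelian counterpart of a theorem of Boggi--Putman--Salter, who used Hodge theory to show that the rational homology of a finite branched cover is generated by loops lying over pairs of pants~\cite{BPS}. The use of the maximum principle on moduli space is modeled on the theorem of the fixed part. The plurisubharmonicity statements we need are due to Toledo for the energy~\cite{toledo}, and are familiar from Forni's work for Hodge norms~\cite{forni}. The passage from finite orbits to finite images uses a result developed around the Shafarevich conjecture~\cite{LR, KR, eyssidieux}. Finally, Lemma~\ref{lem:factors} is a version for bounded orbits of the obstruction found by Formanek--Procesi.

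\subsection{Perspectives}
We do not know whether Theorem~\ref{thm:surface}(2) holds without the assumption that the orbit is bounded. This question would have to be addressed in order to extend our proof of Corollary~\ref{cor:gelander} to Zariski dense representations into complex simple groups. Wiegold's conjecture for finite simple groups is not settled here.

\section{Bounded orbits of surface group representations}\label{sec:surface}
\subsection{Overview}
We first isolate a vanishing principle on the Teichm\"uller space $\Teich$ of $\Sigma$ (Section~\ref{sec:vanishing}). We then apply it to each part of Theorem~\ref{thm:surface} (Sections~\ref{sec:elliptic} and~\ref{sec:finite}). There is nothing to prove when $\Sigma$ is a pair of pants, so we exclude that case.

\subsection{A vanishing principle}\label{sec:vanishing}
Let $\PP$ be a pants decomposition of $\Sigma$. On each pair of pants, fix the structure of a compact Riemann surface with analytically parametrized boundary. Given numbers $m=(m_i)$ with $m_i\geq 4$, insert the flat cylinder $[0,m_i]\times\R/\Z$ along the $i$th curve of $\PP$, and attach a half-infinite cylinder for each puncture. This defines a point $X_\PP(m)\in\Teich$. The following is a standard consequence of Bers' bound on pants decompositions and the collar lemma.

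\begin{fact}\label{fact:models}
There are finitely many pants decompositions $\PP$ such that every point of $\Teich$ lies at uniformly bounded Teichm\"uller distance from the $\Mod(\Sigma)$-orbit of one of the points $X_\PP(m)$.
\end{fact}

We call a function $f\geq 0$ on $\Teich$ \emph{quasi-invariant} if there is $a>0$ such that $f(X')\leq \kappa^a f(X)$ whenever the marked surfaces $X$ and $X'$ are related by a $\kappa$-quasiconformal map.

\begin{lem}\label{lem:vanishing}
Let $f\colon\Teich\to[0,\infty)$ be quasi-invariant, $\Mod(\Sigma)$-invariant, and plurisubharmonic. Assume that for every $\PP$, the function $m\mapsto f(X_\PP(m))$ is bounded and tends to $0$ as $\min_i m_i\to\infty$. Then $f=0$.
\end{lem}
\begin{proof}
By Fact~\ref{fact:models}, $f$ is bounded. It descends to a finite cover of the moduli space which is a smooth connected quasi-projective variety. A bounded plurisubharmonic function on such a variety extends to a smooth compactification, and is therefore constant. The constant is $0$ by assumption.
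\end{proof}

\subsection{Weakly elliptic pairs of pants}\label{sec:elliptic}
Let $\mathcal S=\GL_d\C/\UU(d)$ be the space of Hermitian inner products on $\C^d$. For a compact Riemann surface $X$, possibly with boundary, and a representation $\sigma$ of $\pi_1X$, let $E(X,\sigma)$ be the infimum of the energies $\int_X|du|^2$ of $\sigma$-equivariant maps $u\colon\widetilde X\to\mathcal S$. When $X$ has punctures, we set
\[
E(X,\sigma)=\sup_{X'}E(X',\sigma),
\]
where $X'$ is obtained from $X$ by removing small discs around the punctures. In both cases $E(\cdot,\sigma)$ is quasi-invariant with $a=1$.

\begin{thm}[Toledo~\cite{toledo}, see also~\cite{tosic}]\label{thm:toledo}
For a semisimple representation $\sigma$ of a closed surface group of genus at least $2$, the function $E(\cdot,\sigma)$ is plurisubharmonic on Teichm\"uller space.\footnote{Toledo assumes that the harmonic map is unique. The statement reduces to that case, since the energy is additive over irreducible summands and the determinant contributes a squared Hodge norm.}
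\end{thm}

We will need to estimate energies on long cylinders. For $g\in\GL_d\C$, a \emph{$g$-loop} is a path $\alpha\colon\R\to\mathcal S$ with $\alpha(\theta+1)=g\alpha(\theta)$. Its energy is $\int_0^1|\alpha'|^2$.

\begin{lem}\label{lem:cylinder}
There is a constant $C$, depending only on $d$, with the following property. Let $g$ be weakly elliptic, let $0<\delta\leq 1$, and let $\alpha,\beta$ be $g$-loops of energy at most $\delta^2$ whose initial points are at distance at most $D$.
\begin{enumerate}
\item The loop $\alpha$ extends equivariantly over $[0,\infty)\times\R/\Z$ with energy at most $C\delta$.
\item For $m\geq 4$, the loops $\alpha$ and $\beta$ are the boundary values of an equivariant map over $[0,m]\times\R/\Z$ of energy at most
\[
C\left(\delta+\frac{(D+\log m)^2}{m}\right).
\]
\end{enumerate}
\end{lem}
\begin{proof}
A point $p\in\mathcal S$ defines a piecewise geodesic $g$-loop through the points $g^jp$. A path $p(s)$ thus defines an equivariant map over a cylinder. Since $\mathcal S$ is non-positively curved, the energy density of this map is at most
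\[
|p'(s)|^2+\operatorname{dist}(p(s),gp(s))^2.
\]
A geodesic homotopy over a cylinder of height $1$ joins $\alpha$ to the loop defined by $p=\alpha(0)$, with energy $O(\delta^2)$.

Choose a $p$-orthonormal basis in which $g$ is upper triangular. The logarithms of the singular values of $g$ are $O(\delta)$ and have sum zero, so $\sum_{i,j}|g_{ij}|^2=d+O(\delta^2)$. As $|g_{ii}|=1$, the off-diagonal entries are $O(\delta)$. Let $p(s)$ be the inner product for which the basis becomes orthonormal after dividing its $j$th vector by $(1+\delta s)^j$. Both $|p'(s)|$ and $\operatorname{dist}(p(s),gp(s))$ are $O(\delta/(1+\delta s))$. The square of $\delta/(1+\delta s)$ has integral $\delta$, which proves (1).

For (2), follow this construction from both ends until $s=(m-2)/3$. We reach two points at distance $O(D+\log m)$ from each other, which $g$ displaces by $O(1/m)$. Join them by a geodesic over the remaining cylinder of height $(m-2)/3$. By convexity, the displacement stays $O(1/m)$ along this geodesic, and the estimate follows.
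\end{proof}

\begin{lem}\label{lem:psh}
Let $\sigma\colon\pi_1\Sigma\to\GL_d\C$ be semisimple and map peripheral curves to weakly elliptic elements. Then $E(\cdot,\sigma)$ is finite and plurisubharmonic on $\Teich$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:toledo}, we may assume that $\Sigma$ has punctures. The function is finite by Lemma~\ref{lem:cylinder}(1), and hence continuous by quasi-invariance. Let $(X_t)$ be a small holomorphic disc in $\Teich$. Choose coordinates at the punctures which depend holomorphically on $t$, and use them to identify the ends of $X_t$ with $[0,\infty)\times\R/\Z$. Cut these ends at height $m$, do the same for the mirror image of $X_0$, and glue the two surfaces together. For fixed $m$, we obtain a holomorphic family of closed surfaces $W_{t,m}$ of genus at least $2$. Composing $\sigma$ with the folding map gives a semisimple representation $\hat\sigma$ of their fundamental group. We claim that
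\begin{equation}\label{eq:double}
\lim_{m\to\infty}E(W_{t,m},\hat\sigma)=E(X_t,\sigma)+E(X_0,\sigma).
\end{equation}

The lower bound follows by restricting maps to the two halves. For the upper bound, fix a large $T$. On $X_t$ cut at height $T$, take a smooth equivariant map of energy at most $E(X_t,\sigma)+1/T$. Each end contains a circle on which this map restricts to a loop of energy $O(1/T)$. Discard what lies beyond these circles, and proceed in the same way on the mirror image of $X_0$. Filling the remaining cylinders of $W_{t,m}$ with Lemma~\ref{lem:cylinder}(2) costs $O(T^{-1/2})+o(1)$ as $m\to\infty$. Letting $T\to\infty$ proves~\eqref{eq:double}.

The functions $t\mapsto E(W_{t,m},\hat\sigma)$ are subharmonic by Theorem~\ref{thm:toledo}. They are uniformly bounded, because $W_{t,m}$ is quasiconformal to $W_{0,m}$ with a constant independent of $m$. By dominated convergence, $t\mapsto E(X_t,\sigma)$ is subharmonic.
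\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}(1)]
Consider the $\Mod(\Sigma)$-invariant and quasi-invariant function
\[
f(X)=\sup_{\varphi\in\Mod(\Sigma)}E(X,\rho\circ\varphi).
\]
The Kempf--Ness set maps properly onto the GIT quotient~\cite{neeman}. Since $\rho$ is semisimple with bounded orbit, we can therefore choose conjugates of the representations $\rho\circ\varphi$ whose closure $\mathcal K$ in $\Hom(\pi_1\Sigma,\GL_d\C)$ is compact. Every element of $\mathcal K$ maps pants subgroups, and in particular simple closed curves, to weakly elliptic elements.

Fix a pants decomposition $\PP$ and $0<\delta\leq 1$. Let $\sigma\in\mathcal K$ and let $P$ be one of the compact pairs of pants. The semisimplification of $\sigma|_{\pi_1P}$ is unitary and is a limit of conjugates of $\sigma|_{\pi_1P}$. So there are points $p\in\mathcal S$ that the generators of $\pi_1P$ move as little as we wish. Averaging the inner products in the orbit of such a point with a partition of unity gives an equivariant map over $P$ whose energy, and the energies of whose boundary loops, are at most $\delta^2$. The same point $p$ works for all representations near $\sigma$. Hence finitely many points suffice for all of $\mathcal K$, and the loops on the two sides of a curve of $\PP$ start at distance at most some $D(\delta)$ that does not depend on $\sigma$. Lemma~\ref{lem:cylinder} now gives
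\[
f(X_\PP(m))\leq C'\Big(\delta+\sum_i\frac{(D(\delta)+\log m_i)^2}{m_i}\Big),
\]
where $C'$ depends only on $d$ and $\Sigma$.

Taking $\delta=1$ shows that $f(X_\PP(m))$ is bounded. Taking $\delta$ small shows that it tends to $0$ as $\min_i m_i\to\infty$. In particular $f$ is finite, hence continuous, and it is plurisubharmonic by Lemma~\ref{lem:psh}. By Lemma~\ref{lem:vanishing}, we have $E(X,\rho)=0$ for all $X$.

Represent $w\in\pi_1\Sigma$ by the core of an immersed compact annulus in $X$. An equivariant map sends each circle of this annulus to a path that is at least as long as the translation length of $\rho(w)$. Since the energy can be arbitrarily small, this translation length is zero. So $\rho$ has weakly elliptic image. Being semisimple, it is unitary.
\end{proof}

\subsection{Finite pairs of pants}\label{sec:finite}
We now prove Theorem~\ref{thm:surface}(2). By the first part, we may assume that $\rho$ takes values in $\UU(d)$. By Selberg's lemma, $\rho(\pi_1\Sigma)$ is virtually torsion-free. So there is an integer $N\geq 4$ such that $\rho$ belongs to
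\[
R=\big\{\sigma\in\Hom(\pi_1\Sigma,\UU(d)) : \sigma(w)^N=1\text{ for all $w$ in all pants subgroups}\big\}.
\]
This is a compact real algebraic set, defined over $\Q$ and invariant under conjugation and mapping classes.

The elements of $R$ factor through the quotient $\pi_N$ of $\pi_1\Sigma$ by the $N$th powers of the peripheral curves, which is the fundamental group of a closed hyperbolic orbifold. We fix a torsion-free characteristic subgroup $\Lambda\subset\pi_N$ of finite index such that $\rho(\Lambda)$ is torsion-free too. For $X\in\Teich$, the subgroup $\Lambda$ defines a closed Riemann surface $Y_X$, a branched cover of the compactification of $X$, which depends holomorphically on $X$.

\subsubsection{The orbit is finite}
Let $\sigma\in R$ and let $c\colon\pi_N\to\fu(d)$ be a cocycle for $\Ad\sigma$. It defines an action $v\mapsto\Ad\sigma(w)v+c(w)$ on $\fu(d)$ by Euclidean isometries. We denote by $\|c\|_X^2$ the infimum of the energies over $X$ of the maps $\widetilde Y_X\to\fu(d)$ that are equivariant for this action. Up to a constant factor, $\|c\|_X$ is the Hodge norm of the class of $c$ in $H^1(Y_X,\Ad\sigma)$. It vanishes exactly when $c$ is a coboundary, since restriction to $\Lambda$ is injective in cohomology.

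\begin{fact}\label{fact:hodge}
For cocycles $c_1,\ldots,c_k$, the volume $\|c_1\wedge\cdots\wedge c_k\|_X$ is a plurisubharmonic function of $X$. It is quasi-invariant with $a=k/2$.
\end{fact}
Indeed, as $\Ad\sigma$ is orthogonal, the groups $H^1(Y_X,\Ad\sigma)$ form a polarized real variation of Hodge structure of weight one. The Hodge inner product is thus a holomorphic map from $\Teich$ to a Siegel space. The Siegel space is totally geodesic in the space of all inner products, on which the norm of a fixed multivector is convex. Convex functions on K\"ahler manifolds are plurisubharmonic.

\begin{prop}\label{prop:rigid}
The set $R$ consists of finitely many conjugacy classes.
\end{prop}
\begin{proof}
We use standard properties of semialgebraic sets, for which we refer to~\cite{vdD}. Choose a semialgebraic subset $\Theta\subset R$ that meets each conjugacy class exactly once, and assume that $k=\dim\Theta\geq 1$. Outside a subset of smaller dimension, $\Theta$ is a smooth manifold whose tangent vectors are cocycles. Let $v(X)$ be the $k$-dimensional volume of $\Theta$ for the seminorms $\|\cdot\|_X$. We will show that $v$ is positive and satisfies the hypotheses of Lemma~\ref{lem:vanishing}, which is a contradiction.

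\emph{Positivity.} If $v(X)=0$, then the tangent spaces of $\Theta$ contain non-zero coboundaries on a set of positive measure. This set is semialgebraic, so it has non-empty interior. On a smaller open set, we find a nowhere vanishing vector field whose value at $\sigma$ is the coboundary of some $\eta(\sigma)\in\fu(d)$ depending smoothly on $\sigma$. Its integral curves stay in single conjugacy classes, contrary to the choice of $\Theta$.

\emph{Invariance.} Any other semialgebraic set of representatives is the image of $\Theta$ by a bijection $\sigma\mapsto g(\sigma)\sigma g(\sigma)^{-1}$, where $g$ is semialgebraic, hence smooth outside a subset of smaller dimension. The derivative of $g$ only contributes coboundaries, so $v$ does not depend on $\Theta$. A mapping class sends $\Theta$ to another set of representatives. Therefore $v$ is $\Mod(\Sigma)$-invariant.

\emph{Estimate.} Fix a pants decomposition $\PP$. Let $c$ be tangent to $\Theta$ at $\sigma$, and let $|c|$ be the maximum of its norm on a fixed finite generating set of $\pi_1\Sigma$. Differentiating the equations of $R$ shows that each pants subgroup acts on $\fu(d)$ through a group of isometries of exponent dividing $N$. By Burnside's theorem, this group is finite, of order bounded in terms of $N$ and $d$. Send each vertex of the Bass--Serre tree of $\PP$ to the barycenter of the orbit of $0$ under its stabilizer, first for one vertex in each orbit and then by equivariance. Extend affinely along the edges. In this way every edge is mapped to a segment of length at most $C|c|$, with $C$ independent of $\sigma$ and $c$.

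Compose this map with the map from the universal cover of $X_\PP(m)$ to the tree which collapses the pairs of pants and the ends, and is linear along the inserted cylinders. We obtain
\[
\|c\|^2_{X_\PP(m)}\leq C^2|c|^2\sum_i\frac1{m_i}.
\]
A bounded semialgebraic set of dimension $k$ has finite $k$-dimensional Euclidean volume. Hence
\[
v(X_\PP(m))\leq C'\Big(\sum_i\frac1{m_i}\Big)^{k/2}.
\]
By Fact~\ref{fact:hodge} and Fubini's theorem, $v$ is finite, quasi-invariant, and plurisubharmonic. So Lemma~\ref{lem:vanishing} applies.
\end{proof}

It follows that $\rho$ has finite $\Mod(\Sigma)$-orbit. Moreover, its conjugacy class is a connected component of $R$, so we may assume that $\rho$ has entries in $\overline\Q$.

\subsubsection{The image is finite}
We will use the following result.

\begin{thm}[Lasell--Ramachandran~\cite{LR}, see also~\cite{KR, eyssidieux}]\label{thm:LR}
Let $S$ be a smooth complex projective surface, $F\subset S$ a connected algebraic curve, and $\tau\colon\pi_1S\to\GL_m\overline\Q$ a semisimple representation. If $\tau$ is trivial on the fundamental group of the normalization of each irreducible component of $F$, then $\tau(\pi_1F)$ is finite.
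\end{thm}

Here is the idea. At each place of a number field containing the entries of $\tau$, there is an equivariant pluriharmonic map from $\widetilde S$ to a symmetric space or a building~\cite{corlette, GS}. It is constant on each lift of an irreducible component of $F$, hence on each connected component of the preimage of $F$. So $\tau(\pi_1F)$ is bounded at every place.

\begin{proof}[Proof of Theorem~\ref{thm:surface}(2)]
It suffices to show that each irreducible summand $\sigma\colon\Lambda\to\GL_r\overline\Q$ of $\rho|_\Lambda$ has finite image. Since $\rho(\Lambda)$ is torsion-free,
\begin{equation}\label{eq:trivial}
\text{$\sigma$ is trivial on every loop of $Y_X$ that lies over a pair of pants of $\Sigma$.}
\end{equation}

The curves $Y_X$ form an algebraic family over a finite cover of the moduli space of $\Sigma$. Restrict it to an algebraic curve $B$ whose closure in the Deligne--Mumford compactification passes through a point where a pants decomposition is pinched. After a finite base change, this family extends to a semistable fibration $S\to\overline B$ which has a section and whose total space is a smooth projective surface. The monodromy acts on $\Lambda$ by lifts of mapping classes of $\Sigma$. As $\rho$ has finite orbit, we may also arrange that $\pi_1B$ fixes the conjugacy class of $\sigma$. The non-trivial vanishing cycles of the fibration lie over simple closed curves of $\Sigma$, so $\sigma$ kills them by~\eqref{eq:trivial}.

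The section identifies the fundamental group of $S|_B$ with $\Lambda\rtimes\pi_1B$. By Schur's lemma, for each $\beta\in\pi_1B$ there is a unique $g_\beta\in\PGL_r\overline\Q$ with $\sigma\circ\beta=g_\beta\sigma g_\beta^{-1}$. We obtain a homomorphism
\[
\tau\colon\Lambda\rtimes\pi_1B\to\PGL_r\overline\Q\times\overline\Q^\times,\qquad \tau(\lambda\beta)=\big(\sigma(\lambda)g_\beta,\ \det\sigma(\lambda)\big).
\]
Its image has reductive Zariski closure because $\sigma$ is irreducible. So $\tau$ is semisimple in any faithful linear representation of the target.

A loop $\beta$ around a point of $\overline B\smallsetminus B$ acts on $\Lambda$ by a product of Dehn twists along vanishing cycles that avoid the base point. Therefore $\sigma\circ\beta=\sigma$ and $\tau(\beta)=1$. By van Kampen's theorem, $\pi_1S$ is the quotient of $\Lambda\rtimes\pi_1B$ by these loops and the vanishing cycles. Hence $\tau$ factors through $\pi_1S$.

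Let $F$ be a fiber over a point where a pants decomposition is pinched. Each of its components is rational or lies over a pair of pants, so the hypothesis of Theorem~\ref{thm:LR} holds by~\eqref{eq:trivial}. The map $\Lambda\to\pi_1S$ factors through $\pi_1F$, and thus $\tau(\Lambda)$ is finite. Since $\GL_r\to\PGL_r\times\GL_1$ has finite kernel, $\sigma(\Lambda)$ is finite.
\end{proof}

\section{Bounded orbits of free group representations}\label{sec:free}
\subsection{Overview}
Throughout this section, $n\geq 3$. We prove the two assertions of Theorem~\ref{thm:free} in Sections~\ref{sec:compact} and~\ref{sec:closures}, and the corollaries in Section~\ref{sec:corollaries}. The automorphisms that have no counterpart for surfaces are the \emph{transvections}. Given three distinct elements $x,y,z$ of a basis of $F_n$ and any $w\in\langle x,y\rangle$, the transvection replaces $z$ by $wz$ and fixes the rest of the basis. The link with Theorem~\ref{thm:surface} is the following.

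\begin{fact}\label{fact:factor}
If $\Sigma$ is a sphere with $n+1$ punctures, then every pants subgroup of $\pi_1\Sigma\cong F_n$ is a free factor of rank $2$.
\end{fact}
To see this, choose geometric generators with $c_0\cdots c_n=1$ such that the boundary curves of the pair of pants are the products of three consecutive blocks. Omitting a generator from the third block gives a basis. In each of the other two blocks, one generator can be replaced by the product of the block.

\subsection{Compactness}\label{sec:compact}
The first assertion of Theorem~\ref{thm:free} follows from Theorem~\ref{thm:surface}(1), Fact~\ref{fact:factor}, and the next lemma.

\begin{lem}\label{lem:factors}
If $\rho\colon F_n\to\GL_d\C$ is semisimple with bounded $\Out(F_n)$-orbit, then every free factor of rank $2$ has weakly elliptic image.
\end{lem}
\begin{proof}
Let $x,y,z$ be distinct elements of a basis, let $\Delta=\rho(\langle x,y\rangle)$, and let $A$ be the Zariski closure of $\Delta$. The space $\mathcal B$ of regular functions on $A$ that are bounded on $\Delta$ is invariant under right translation by $\Delta$, hence by $A$. Let $M\subset A$ be the kernel of this action. Every function in $\mathcal B$ is constant on $M$. By Noetherianity, $M$ is already the kernel of the action on a finite-dimensional invariant subspace of $\mathcal B$. On that subspace $\Delta$ preserves the norm $\sup_\Delta|\cdot|$, so $\Delta$ is relatively compact in $A/M$, and hence in $A/M^\circ$. It now suffices to prove that $M^\circ$ is unipotent, because $M^\circ$ then acts trivially on the semisimplification of the $A$-module $\C^d$.

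The eigenvalues of the images of primitive elements are uniformly bounded. Applying this to $x^ky$ and $xy^k$ for $k\in\Z$, we see that the determinant on any $A$-invariant subspace $W\subset\C^d$ has modulus $1$ on $\Delta$. It thus belongs to $\mathcal B$, and
\begin{equation}\label{eq:traceless}
\tr(\xi|_W)=0\quad\text{for all }\xi\in\operatorname{Lie}M.
\end{equation}

For $a\in A$, let $\rho_a$ be obtained from $\rho$ by replacing $\rho(z)$ with $a\rho(z)$. Its image has the same Zariski closure as that of $\rho$, so it is semisimple. The functions $a\mapsto\tr\rho_a(w)$ belong to $\mathcal B$, since $\rho_a$ lies in the orbit of $\rho$ when $a\in\Delta$. So $\rho_a$ is conjugate to $\rho$ for all $a\in M$. Differentiating, we find for each $\xi\in\operatorname{Lie}M$ a matrix $\eta$ that commutes with $A$ and satisfies
\[
\eta-\xi=\rho(z)\,\eta\,\rho(z)^{-1}.
\]
Taking the traces of the squares gives $\tr(\xi^2)=2\tr(\eta\xi)$. The generalized eigenspaces $W_\lambda$ of $\eta$ are $A$-invariant and $\eta$ commutes with $\xi$, so $\tr(\eta\xi)=\sum_\lambda\lambda\tr(\xi|_{W_\lambda})=0$ by~\eqref{eq:traceless}. Thus $\tr(\xi^2)=0$ on $\operatorname{Lie}M$. It follows that $M$ contains no non-trivial torus, and $M^\circ$ is unipotent.
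\end{proof}

\subsection{Orbit closures}\label{sec:closures}
Let $H$ be a compact Lie group and let $\rho\in\Hom(F_n,H)=H^n$ have dense image. We denote by $\mathcal O$ the closure of its $\Aut(F_n)$-orbit, and we fix an $H$-invariant inner product on the Lie algebra $\fh$ of $H$. We view $H$ and its closed subgroups as real algebraic groups. Recall that a manifold or a map is \emph{Nash} if it is smooth and semialgebraic.

\subsubsection{Generic points}
\begin{lem}\label{lem:generic}
Let $Y\subset H^n$ be a Nash submanifold and $x,y\in F_n$. Every non-empty open subset of $Y$ contains a non-empty open semialgebraic subset $V$ with the following property. There are a closed subgroup $L\subset H$ and a Nash map $g\colon V\to H$ such that
\[
\overline{\sigma(\langle x,y\rangle)}\subset g(\sigma)Lg(\sigma)^{-1}
\]
for all $\sigma\in V$, with equality on a residual subset of $V$.
\end{lem}
\begin{proof}
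For a closed subgroup $L$, the set $Y_L$ of all $\sigma\in Y$ such that $\sigma(\langle x,y\rangle)$ is conjugate into $L$ is closed and semialgebraic. Closed subgroups satisfy the descending chain condition, so we can choose $L$ minimal such that $Y_L$ has an interior point in the given open set. Choose the conjugating element $g(\sigma)$ semialgebraically. It is Nash on a smaller open set $V$. For each proper closed subgroup $L'\subset L$, the set $Y_{L'}\cap V$ is nowhere dense. There are only countably many such sets, because $H$ has countably many conjugacy classes of closed subgroups. Equality holds outside their union.
\end{proof}

\begin{defn}
A non-empty Nash submanifold $Y\subset H^n$ is \emph{admissible} if it is contained in $\mathcal O$ and the representations with dense image in $H$ are dense in $Y$.
\end{defn}

The point $\{\rho\}$ is admissible. Having dense image is a $G_\delta$ condition, so it holds on a residual subset of any admissible manifold.

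Given $\sigma\in H^n$, we let $F_n$ act on $\fh$ through $\Ad\sigma$ and identify tangent vectors at $\sigma$ with cocycles $c(w)=\dot\sigma(w)\sigma(w)^{-1}$. We write $\fa_{xy}$ for the Lie algebra of the closure of $\sigma(\langle x,y\rangle)$.

\begin{lem}\label{lem:tangent}
Let $Y$ be an admissible manifold of maximal dimension. For $\sigma$ in a residual subset of $Y$, the following holds for all distinct elements $x,y,z$ of any basis of $F_n$ and all $\xi\in\fa_{xy}$.
\begin{enumerate}
\item The cocycle with value $\xi$ on $z$ and $0$ on the rest of the basis is tangent to $Y$.
\item There is $\eta\in\fa_{yz}^\perp$ such that $y\eta=\eta$ and $\xi^\perp=\eta-z\eta$, where $\xi^\perp$ is the orthogonal projection of $\xi$ to $\fa_{yz}^\perp$.
\end{enumerate}
\end{lem}
\begin{proof}
There are countably many bases, so we may fix the basis and $x,y,z$. Take $V$, $L$, and $g$ as in Lemma~\ref{lem:generic} for the pair $(x,y)$. Define a Nash map $\Phi\colon V\times L^\circ\to H^n$ by letting $\Phi(\sigma,a)$ be the representation obtained by replacing $\sigma(z)$ with $g(\sigma)ag(\sigma)^{-1}\sigma(z)$. When equality holds in Lemma~\ref{lem:generic}, the representation $\Phi(\sigma,a)$ is a limit of images of $\sigma$ by transvections, and its image has the same closure as that of $\sigma$. Hence $\Phi$ takes values in $\mathcal O$, and $\Phi(\sigma,a)$ has dense image for a dense set of pairs $(\sigma,a)$.

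Near a point where its rank is maximal, $\Phi$ is therefore a submersion onto an admissible manifold. So its rank is everywhere at most $\dim Y$. Since $\Phi(\sigma,1)=\sigma$, the image of the derivative of $\Phi$ at $(\sigma,1)$ is $T_\sigma Y$. This proves (1) on a residual subset of $V$, and the union of such sets $V$ is dense in $Y$.

Now apply Lemma~\ref{lem:generic} to the pair $(y,z)$ and differentiate the inclusion at a point of equality. We see that the restriction to $\langle y,z\rangle$ of any cocycle tangent to $Y$ is the sum of a coboundary and a cocycle with values in $\fa_{yz}$. Its projection to the $\langle y,z\rangle$-module $\fa_{yz}^\perp$ is thus a coboundary. For the cocycle in (1), this is statement (2).
\end{proof}

\subsubsection{Comparing free factors}
\begin{prop}\label{prop:full}
If $\sigma\colon F_n\to H$ has dense image and satisfies statement (2) of Lemma~\ref{lem:tangent} for every basis, then $\fa_{xy}=\fh$ for all distinct elements $x,y$ of any basis.
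\end{prop}
\begin{proof}
Fix a basis. The letters $x,y,z$ will denote distinct elements of it.

\emph{Step 1: the subspace $\fm_y=(1-y)\fa_{xy}$ does not depend on $x$.}
Since $y$ acts by an isometry, $(1-y)\fa_{xy}$ is the set of vectors of $\fa_{xy}$ that are orthogonal to all the fixed vectors of $y$ in $\fh$. Let $\xi$ be such a vector and take $\eta$ as in Lemma~\ref{lem:tangent}(2). Then
\[
|\xi^\perp|^2=|\eta-z\eta|^2=2\langle\eta-z\eta,\eta\rangle=2\langle\xi^\perp,\eta\rangle=2\langle\xi,\eta\rangle=0.
\]
So $\xi\in\fa_{yz}$, and hence $\xi\in(1-y)\fa_{yz}$. The other inclusion follows by exchanging $x$ and $z$.

\emph{Step 2: the sum $\fh'$ of all the $\fa_{xy}$ is $H$-invariant.}
Let $\ft_x$ be the Lie algebra of the closure of $\langle\sigma(x)\rangle$, and set $\fs_x=\fm_x+\ft_x$. By Step~1, $\fs_x\subset\fa_{xy}$ for every $y$. We claim that
\[
\fa_{xy}=\fs_x+\fs_y.
\]
Indeed, let $A$ be the closure of $\sigma(\langle x,y\rangle)$. The subspace $\fm_x+\fm_y$ is the orthogonal complement of the $A$-invariant vectors in $\fa_{xy}$, so it is the Lie algebra of the closed subgroup $[A,A^\circ]$. The center of $A/[A,A^\circ]$ has finite index, so its commutator subgroup is finite by Schur's theorem. Thus $\fm_x+\fm_y$ is also the Lie algebra of $[A,A]$. The compact abelian group $A/[A,A]$ is the product of the images of the closures of $\langle\sigma(x)\rangle$ and $\langle\sigma(y)\rangle$, which proves the claim.

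It follows that $\fh'=\sum_x\fs_x$. We have $(1-z)\fs_x\subset(1-z)\fa_{xz}=\fm_z$, and also $(1-z)\fs_z\subset\fm_z$. Therefore
\begin{equation}\label{eq:moved}
(1-z)\fh'\subset\fm_z\subset\fh'
\end{equation}
for every $z$ in the basis. As $\sigma$ has dense image, $\fh'$ is $H$-invariant.

\emph{Step 3: $\fh'$ does not depend on the basis.}
It is unchanged when basis elements are permuted or inverted. Suppose that $x$ is replaced by $xy$, and apply Step~2 to the new basis. The new subspace attached to $xy$ lies in $\fa_{xy}$, because $\langle xy,y\rangle=\langle x,y\rangle$. Since $n\geq 3$, each of the other basis elements belongs to a pair that is common to both bases, so its subspace lies in $\fh'$ too. The new sum is thus contained in $\fh'$, and the reverse inclusion is proved in the same way. These moves connect all bases.

\emph{Step 4: $\fh'=\fh$.}
Let $H'$ be the subgroup generated by the identity components of the closures of the groups $\sigma(\langle x,y\rangle)$. It is closed, being generated by compact connected subgroups of a compact Lie group. By Step~2, $\fh'$ is an $H$-invariant ideal, so $H'$ is normal with Lie algebra $\fh'$. By Step~3, every free factor of rank $2$ has finite image in the compact Lie group $H/H'$. Embed $H/H'$ in a unitary group. By Fact~\ref{fact:factor} and Theorem~\ref{thm:surface}(2), the image of $F_n$ in $H/H'$ is finite. This image is also dense, so $\fh'=\fh$.

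\emph{Step 5: conclusion.}
Let now $\xi\in\fa_{xy}$ be arbitrary, and take $\eta$ as in Lemma~\ref{lem:tangent}(2). By Step~4 and~\eqref{eq:moved}, the vector $\xi^\perp=(1-z)\eta$ lies in $\fm_z\subset\fa_{yz}$, so it is zero. Hence $\fa_{xy}\subset\fa_{yz}$ for all $x,y,z$. All the algebras $\fa_{xy}$ are therefore equal, and their sum is $\fh$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:free}]
Let $Y$ be an admissible manifold of maximal dimension. By Proposition~\ref{prop:full} and Lemma~\ref{lem:tangent}(1), its tangent space at a generic point is all of $\fh^n$. So $Y$ is open in $H^n$ and contains an admissible box $V_1\times\cdots\times V_n$, where each $V_i\subset H$ is open and connected.

This box has maximal dimension. By Proposition~\ref{prop:full}, for a residual set of its points $(h_1,\ldots,h_n)$, the closure of $\langle h_2,h_3\rangle$ contains $H^\circ$. For such a point, $H^\circ h_1\times\{(h_2,\ldots,h_n)\}$ lies in $\mathcal O$, and all its elements generate the same closed subgroup. The box therefore remains admissible when $V_1$ is replaced by the connected component of $H$ that contains it. Repeating the argument for each coordinate, we find that $\mathcal O$ contains a connected component of $H^n$.

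This component is open, so it meets the orbit of $\rho$. The union of its finitely many images under $\Aut(F_n)$ is closed, contains the orbit, and is contained in $\mathcal O$. It is thus equal to $\mathcal O$.
\end{proof}

\subsection{Dense and finite orbits}\label{sec:corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:gelander}]
Embed $K$ in a unitary group and apply Theorem~\ref{thm:free} with $H=K$. As $K^n$ is connected, the orbit is dense. When $K$ is semisimple, the pairs that generate a dense subgroup form a non-empty open subset of $K^2$ (see~\cite{gelander}). The first two coordinates of some point of the orbit form such a pair.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
A representation with finite image clearly has finite orbit. Conversely, let $\rho$ be semisimple with finite orbit. By Theorem~\ref{thm:free}, the closure $H$ of its image is compact, and only finitely many characters occur on the connected component of $\rho$ in $H^n$. All the representations in this component are therefore conjugate to $\rho$. So every cocycle $F_n\to\fh$ is a coboundary in $\mathfrak{gl}_d\C$. Since $\fh$ has an $H$-invariant real complement, it is also a coboundary in $\fh$. This gives $n\dim\fh\leq\dim\fh$, and $H$ is finite.

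For the second assertion, we may induce the representation and assume that $\Gamma=\Aut(F_n)$. The character of its restriction to $\Inn(F_n)\cong F_n$ is fixed by $\Out(F_n)$. The semisimplification of this restriction thus has finite image, and its kernel acts by unipotent matrices.
\end{proof}

\begin{thebibliography}{BGMW22}

\bibitem[Bas80]{bass} H.~Bass, \emph{Groups of integral representation type}, Pacific J. Math. \textbf{86} (1980).

\bibitem[BFM24]{BFM} Y.~Bouilly, G.~Faraco, and A.~Maret, \emph{Mapping class group orbit closures for Deroin--Tholozan representations}, arXiv:2411.10269.

\bibitem[BGMW22]{BGMW} I.~Biswas, S.~Gupta, M.~Mj, and J.~P. Whang, \emph{Surface group representations in $\mathrm{SL}_2(\C)$ with finite mapping class orbits}, Geom. Topol. \textbf{26} (2022).

\bibitem[BKMS18]{BKMS} I.~Biswas, T.~Koberda, M.~Mj, and R.~Santharoubane, \emph{Representations of surface groups with finite mapping class group orbits}, New York J. Math. \textbf{24} (2018).

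\bibitem[BPS24]{BPS} M.~Boggi, A.~Putman, and N.~Salter, \emph{Generating the homology of covers of surfaces}, Bull. Lond. Math. Soc. \textbf{56} (2024).

\bibitem[CDM26]{CDM} S.~Cantat, C.~Dupont, and F.~Martin-Baillon, \emph{Rigidity of the dynamics of $\Aut(F_n)$ on representations into a compact group}, preprint (2026).

\bibitem[CL09]{CL} S.~Cantat and F.~Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier \textbf{59} (2009).

\bibitem[Cor88]{corlette} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988).

\bibitem[CV26]{CV} T.~Cohen and I.~Vigdorovich, \emph{On the maximal size of irredundant generating sets in Lie groups and algebraic groups}, preprint (2026).

\bibitem[DT19]{DT} B.~Deroin and N.~Tholozan, \emph{Supra-maximal representations from fundamental groups of punctured spheres to $\PSL(2,\R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

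\bibitem[Eys04]{eyssidieux} P.~Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. \textbf{156} (2004).

\bibitem[For02]{forni} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem[FP92]{FP} E.~Formanek and C.~Procesi, \emph{The automorphism group of a free group is not linear}, J. Algebra \textbf{149} (1992).

\bibitem[Gel08]{gelander} T.~Gelander, \emph{On deformations of $F_n$ in compact Lie groups}, Israel J. Math. \textbf{167} (2008).

\bibitem[Gel24]{gelander-survey} T.~Gelander, \emph{$\Aut(F_n)$ actions on representation spaces}, J. Algebra (2024).

\bibitem[GL09]{GL} F.~Grunewald and A.~Lubotzky, \emph{Linear representations of the automorphism group of a free group}, Geom. Funct. Anal. \textbf{18} (2009).

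\bibitem[Gol07]{goldman} W.~M. Goldman, \emph{An ergodic action of the outer automorphism group of a free group}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem[GS92]{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[KR98]{KR} L.~Katzarkov and M.~Ramachandran, \emph{On the universal coverings of algebraic surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{31} (1998).

\bibitem[KS16]{KS} T.~Koberda and R.~Santharoubane, \emph{Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. \textbf{206} (2016).

\bibitem[LL24]{LL} A.~Landesman and D.~Litt, \emph{Canonical representations of surface groups}, Ann. of Math. \textbf{199} (2024).

\bibitem[LR96]{LR} B.~Lasell and M.~Ramachandran, \emph{Observations on harmonic maps and singular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{29} (1996).

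\bibitem[Lub11]{lubotzky} A.~Lubotzky, \emph{Dynamics of $\Aut(F_n)$ actions on group presentations and representations}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[Mar24]{maret} A.~Maret, \emph{Totally elliptic surface group representations}, arXiv:2411.19748.

\bibitem[Nee85]{neeman} A.~Neeman, \emph{The topology of quotient varieties}, Ann. of Math. \textbf{122} (1985).

\bibitem[Tol12]{toledo} D.~Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Tos24]{tosic} O.~To\v{s}i\'c, \emph{Non-strict plurisubharmonicity of energy on Teichm\"uller space}, Int. Math. Res. Not. (2024), no.~9.

\bibitem[vdD98]{vdD} L.~van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\end{thebibliography}

\end{document}
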